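# Counting extensions of the function field of a surface over a finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count field extensions by discriminant over function fields of surfaces over finite fields of large characteristic. We obtain an asymptotic formula in every even degree, and an analogue of the Davenport–Heilbronn theorems over $\mathbb F_q(x,y)$.

## 1 Introduction

The problem of counting field extensions of a given degree by discriminant has been studied almost entirely over global fields. There the number of $S_n$-extensions is expected to grow linearly in the norm of the discriminant, with a product of local masses as the leading constant. This is known for $n=3$ [DH, DW] and for $n=4,5$ [B1, B2, BSW]. Landesman and Levy [LL] treat every $n$ over $\mathbb F_q(t)$ when $q$ is large.

The same problem can be posed over the function field of a surface, where it asks for the number of branched covers of the surface. There are finiteness theorems of Hermite–Minkowski type in this setting [Hi]. Wan [Wa] has studied the number of effective divisors, and triple planes have been classified when the branch curve has small degree [CM]. To our knowledge, however, the number of extensions of degree $n$ was not known for any $n\ge3$, even on a logarithmic scale. In this article we determine it asymptotically for $n=3$ and for all even $n$, in large characteristic.

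Let $\mathbb F_q$ have characteristic $p$, and put $F_0=\mathbb F_q(x,y)$. A finite separable extension $L/F_0$ is *geometric* if its field of constants is $\mathbb F_q$. Its discriminant is an effective divisor on $\mathbb P^2$ of even degree $b(L)$. For a geometric extension $F/F_0$, let $N_n(F,b)$ be the sum of $1/\#\mathrm{Aut}(L/F)$ over the isomorphism classes of geometric degree-$n$ extensions $L/F$ with $b(L)=b$. Let $\tau(j)$ be the dimension of the space of ternary forms of degree $j$.

**Theorem 1.** *Suppose that $p$ exceeds a suitable absolute constant. Write $b=6k-2\gamma$ with $\gamma\in\{0,1,2\}$. Then, as $b\to\infty$,*
$$N_3(F_0,b)\sim\frac{q^{\tau(\gamma)}-1}{(q-1)^2}\;q^{\tau(k)+\tau(2k-\gamma)+\tau(3k-2\gamma)-\tau(k-\gamma)}.$$

The right side is $q^{13b^2/72+O(b)}$. The proof shows that almost all of these fields have squarefree discriminant. When $b=6k$, almost all come from normal surfaces $z^3+uz+v=0$ with $\deg u=2k$ and $\deg v=3k$.

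We deduce the analogue of the theorem of Davenport and Heilbronn on class groups. Let $\mathrm{Cl}(L)$ be the divisor class group of the normalization of $\mathbb P^2$ in $L$.

**Corollary 2.** *For $p$ as in Theorem 1, the sum of $\#\mathrm{Cl}(L)[3]-1$ over the quadratic extensions $L/F_0$ with $b(L)=b$ is asymptotic to $2N_3(F_0,b)$.*

In even degree we need no parametrization of rings of rank $n$, and so $n$ may be arbitrary.

**Theorem 3.** *Let $n$ be even, and let $p$ be sufficiently large in terms of $n$. As $b\to\infty$ through even integers,*
$$N_n(F_0,b)\sim c\,q^{(b-2n+4)(b-3n/2+6)/n},$$
*where $c>0$ depends only on $q$, $n$ and $b\bmod n$.*

This is a special case of a theorem over a general base. Let $g_F$ be the greatest common divisor of the degrees of the divisors on the normalization of $\mathbb P^2$ in $F$. A relative discriminant is twice a divisor class. Hence $N_n(F,b)=0$ unless $b\equiv n\,b(F)\pmod{2g_F}$.

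**Theorem 4.** *Let $F/F_0$ be geometric, let $n$ be even, and put $m=n[F:F_0]$. Let $p$ be sufficiently large in terms of $m$. Fix a residue class modulo $m$ on which $b\equiv n\,b(F)\pmod{2g_F}$. There are an integer $a\geq0$ and a constant $c>0$ such that, as $b\to\infty$ in this class,*
$$N_n(F,b)\sim c\,q^{(b-2a)(b-3a+3m/2)/m}.$$
*Almost all of the fields counted are quadratic over one of the finitely many extensions $L_0/F$ of degree $n/2$ with $b(L_0)=a$.*

The values of $a$ and $c$ are described in Section 6. In contrast with the case of global fields, the $S_n$-extensions have density zero for every even $n\ge4$.

For odd $n\ge5$ we do not obtain an asymptotic formula. In every degree, however, we determine the exponent to within an absolute factor.

**Theorem 5.** *Let $n\ge2$ and $\epsilon>0$. If $p$ and $b$ are sufficiently large in terms of $n$ and $\epsilon$, then*
$$q^{b^2/(6n)}\le\sum_{b'\le b}N_n(F_0,b')\le q^{(1/n+\epsilon)b^2}.$$

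**Methods.** Our main estimate says that a family of covers $Y\to\mathbb P^2$, with arbitrary singularities and ramification, has at most about $4\chi(\mathcal O_Y)$ moduli. We bound the number of moduli by half the class of the branch curve, using the normal sheaf as in [AC, DiH]. We then bound the class using Noether's formula. For generic covers the corresponding identities are classical; see [K]. Singular points can move inseparably in characteristic $p$, but we show that this costs only $O(b^2/p)$ parameters.

To pass from dimensions to point counts, we describe fields by small integral elements, as in [S, EV], and apply Bézout's inequality. This step and the previous one are the reasons for taking $p$ large.

In even degree, $\chi(\mathcal O_Y)$ can be near its maximum only when there is a subfield of index two with small discriminant. In degree three, we combine the main estimate with a second bound coming from binary cubic forms. In both cases the remaining fields correspond to orbits in explicit spaces of sections. As in [BSW], we count these orbits one Steinitz class at a time and then sum over the classes.

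Section 2 contains the bound for the class of the branch curve. Section 3 proves the main estimate and converts it into a point count. Sections 4 and 5 treat even degree and degree three, and Section 6 assembles the proofs.

## 2 Preliminaries

### 2.1 Notation

We always assume that $p$ exceeds the degree of the covers under discussion. Implied constants depend only on that degree unless we say otherwise.

A *cover* of degree $n$ over a perfect field $K$ is a normal, geometrically integral surface $Y$ with a finite morphism $\pi:Y\to\mathbb P^2$ of degree $n$. We write $b=b(Y)$ for the degree of its discriminant, $B$ for its reduced branch curve, and $H$ for the pullback of a line. The degree of a divisor is its intersection number with $H$.

The sheaf $\mathcal A=\pi_*\mathcal O_Y$ is a vector bundle of degree $-b/2$. Put $A_j(Y)=H^0(\mathcal A(j))$. This is the space of homogeneous elements of degree $j$ in $K(Y)(x_0)$ that are integral over $K[x_0,x_1,x_2]$.

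In the rest of this section, $K$ is algebraically closed. By Abhyankar's lemma, $\pi$ has the formal local form $(u,z)\mapsto(u,z^e)$ above the smooth points of $B$.

### 2.2 Restriction to a line

Let $\ell$ be a general line. Bertini's theorem [J, Théorème 6.3] says that the inverse image of $\ell$ in an irreducible variety dominating $\mathbb P^2$ is irreducible. Applying this to the Galois closure, we see that the smooth curve $C=\pi^{-1}(\ell)$ has the same monodromy group as $Y$. Its genus is $b/2-n+1$.

Write $\mathcal A|_\ell=\bigoplus_{i=0}^{n-1}\mathcal O(-e_i)$ with the $e_i$ nondecreasing. Then
$$0\le e_i\le b/n,\qquad\sum e_i=b/2.\tag{1}$$
For the upper bound, note that $\mathcal A^\vee|_\ell=\pi_*\omega_{C/\ell}$. Thus $\omega_{C/\ell}(-e_iH)$ has a nonzero section, and its degree is $b-ne_i$.

For a torsion-free sheaf $\mathcal V$ on $\mathbb P^2$, repeated restriction to $\ell$ gives
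$$h^0(\mathcal V)\le\sum_{\substack{j\ge0\\ H^0(\mathcal V(-j))\ne0}}h^0(\mathcal V(-j)|_\ell).\tag{2}$$
With Serre duality, this yields
$$\chi(\mathcal O_Y)\le1+h^2(\mathcal O_Y)\le1+\tfrac12\sum e_i^2\le 1+\frac{b^2}{4n}.\tag{3}$$

### 2.3 The class of the branch curve

Let $B_i$ be the components of $B$, with degrees $b_i$ and normalizations $\nu_i:\tilde B_i\to\mathbb P^2$. Let $\mathcal M_i$ be the image of $\nu_i^*\Omega_{\mathbb P^2}\to\Omega_{\tilde B_i}$. Since $\Omega_{\mathbb P^2}(2)$ is globally generated, so is $\mathcal M_i(2)$. Put $t_i=\deg\mathcal M_i(2)\ge0$. The *class* of $B$ is $t=\sum t_i$.

**Proposition 2.1.** *Let $S$ be the minimal resolution of $Y$. Then $R=K_S+3H$ is effective and nef, and*
$$0\le t\le8\chi(\mathcal O_S)+6b\le8\chi(\mathcal O_Y)+6b.$$

*Proof.* The class $R$ is represented by the ramification divisor of $\sigma:S\to\mathbb P^2$. By the cone theorem [Mo], every $K_S$-negative extremal ray is spanned by a curve $\Gamma$ with $-3\le K_S\Gamma<0$. By minimality $\Gamma$ is not contracted by $\sigma$, so $H\Gamma\ge1$. Hence $R$ is nef. Also $RH=b$.

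Choose a component $R_i$ of $R$ dominating $B_i$. Since $R$ is effective and nef, we have $R_i^2\le RR_i$. Adjunction gives
$$t_i\le2g(\tilde B_i)-2+2b_i\le R_i^2+K_SR_i+2b_i\le2RR_i.$$
Summing over $i$, we get $t\le2R^2$.

Next let $\mathcal W=\Omega_S(2H)$, whose determinant $R+H$ is nef. Let $\theta$ be a general section of $\Omega_{\mathbb P^2}(2)$. Its image in $\mathcal M_i(2)$ has $t_i$ zeros, all at smooth points of $B$. Near such a point write $B=\{v=0\}$ and $\theta=\theta_1\,du+\theta_2\,dv$. At a ramification point above it we have $v=z^e$ with $e\ge2$, and
$$\sigma^*\theta=\theta_1\,du+e\,\theta_2z^{e-1}dz.$$
The zero scheme of $\sigma^*\theta$ there contains the scheme $\theta_1=z=0$.

The same local form shows that the divisorial part $D$ of the zero scheme is contracted by $\sigma$, so $D^2\le0$. The residual section of $\mathcal W(-D)$ has a finite zero scheme of length at least $t$. Therefore
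$$t\le c_2(\mathcal W(-D))=c_2(\mathcal W)-(R+H)D+D^2\le c_2(\mathcal W).$$

We have $R^2=K_S^2+6b-9n$ and $c_2(\mathcal W)=c_2(S)+2b-2n$. By Noether's formula,
$$\tfrac32t\le R^2+c_2(\mathcal W)\le12\chi(\mathcal O_S)+8b.$$
Finally, $\chi(\mathcal O_S)\le\chi(\mathcal O_Y)$ by the Leray spectral sequence. ∎

In particular $\chi(\mathcal O_Y)\ge-3b/4$. For $j\ge b/n$ we have $H^2(\mathcal A(j))=0$ by (1), so Riemann–Roch gives
$$\dim A_j(Y)\ge\tfrac12nj(j+3)-\tfrac12jb-\tfrac34b.\tag{4}$$

## 3 Parametrization of extensions by polynomials

For $J\ge1$, let $\mathbb A_J$ be the affine space over $\overline{\mathbb F}_p$ of polynomials
$$P=z^n+a_1z^{n-1}+\dots+a_n,$$
where $a_i$ is a form of degree $iJ$ in $x_0,x_1,x_2$. Absolute irreducibility is an open condition on $P$. An absolutely irreducible $P$ defines a cover $Y$ together with a root $\alpha\in A_J(Y)$.

A *family* is an irreducible closed subvariety $V\subset\mathbb A_J$ containing an absolutely irreducible polynomial. Its generic point defines a cover $Y_V$ over an algebraic closure $\Omega$ of the function field of $V$. We define its *number of moduli* to be
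$$\mu(V)=\dim V-\dim A_J(Y_V).$$
The generic polynomial is determined by $Y_V$ and the coordinates of $\alpha$. So $\mu(V)$ is at most the transcendence degree of any field of definition of $Y_V$.

### 3.1 Specialization

**Lemma 3.1.** *Let $Y$ be the cover defined by an irreducible polynomial $P_0\in V(\overline{\mathbb F}_p)$.*

(a) *We have $\dim A_j(Y)\ge\dim A_j(Y_V)$ for all $j$.*

(b) *If $Y_V$ has an involution $\iota$ over $\mathbb P^2$, then $Y$ has an involution $\iota_0$ over $\mathbb P^2$ with $b(Y/\iota_0)\le b(Y_V/\iota)$.*

*Proof.* Choose a valuation ring $O$ of $\Omega$, with residue field $\overline{\mathbb F}_p$, dominating the local ring of $V$ at $P_0$. Let $\Lambda$ be the localization of $O[x_0,x_1,x_2]$ at the polynomials with nonzero reduction. The discriminant of the generic polynomial is a unit in $\Lambda$. So $\Lambda[\alpha]$ is integrally closed, and its residue field is $\overline{\mathbb F}_p(Y)(x_0)$.

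A subspace of $\Omega^N$ meets $O^N$ in a direct summand. After clearing denominators, it follows that for any subspace $U\subset A_j(Y_V)$, the reduction of $U\cap\Lambda[\alpha]$ has dimension $\dim U$. By Gauss's lemma, the elements of $U\cap\Lambda[\alpha]$ have characteristic polynomials over $O[x_0,x_1,x_2]$. Their reductions therefore lie in $A_j(Y)$, which proves (a).

The involution $\iota$ preserves $\Lambda[\alpha]$. Its reduction $\iota_0$ is nontrivial because $\alpha-\iota\alpha$ is a unit. Taking $U$ to be the space of invariants gives $\dim A_j(Y/\iota_0)\ge\dim A_j(Y_V/\iota)$. Comparing Hilbert polynomials proves (b). ∎

### 3.2 The number of moduli

**Theorem 3.2.** *Every family $V\subset\mathbb A_J$ satisfies*
$$\mu(V)\le4\chi(\mathcal O_{Y_V})+O(J+J^2/p).$$

*Proof.* We use the notation of §2.3 for $Y_V$. Let $P$ be the generic polynomial, and let $K\subset\Omega$ be the separable closure of the function field of $V$. Let $f_i$ be an equation of $B_i$ with some coefficient equal to $1$. Each $f_i$ divides $\mathrm{disc}\,P$, which has degree $n(n-1)J$.

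We first construct an extension $K'/K$, generated by $O(J^2/p)$ elements, over which the $f_i$ and the smooth curves $\tilde B_i$ with their maps to $\mathbb P^2$ are defined. All fields between $K$ and $\Omega$ are separably closed, so a closed point that is not rational has degree at least $p$. We adjoin three kinds of elements.

1. If $f_i$ is not defined over $K$, then $f_i^p$ divides $\mathrm{disc}\,P$. These $f_i$ have total degree $O(J/p)$. We adjoin their $O(J^2/p^2)$ coefficients.
2. The singular scheme of $B_i$ has length at most $b_i^2$, so it has at most $b_i^2/p$ points that are not rational. We adjoin two coordinates for each.
3. We resolve $B_i$ by successive blow-ups. When we blow up a rational point of multiplicity $w\ge2$, the strict transform meets the exceptional line in a scheme of length $w$. At most $w/p$ of its points are not rational, and we adjoin one coordinate for each. Over the whole resolution, $\sum w\le\sum w(w-1)\le b_i^2$.

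This gives the required field $K'$.

The derivations $D$ of $K'$ form a $K'$-vector space of dimension $\dim V$. Extend each $D$ to $K'(x_0,x_1,x_2)$ by setting $Dx_j=0$, and then uniquely to $L'=K'(x_0,x_1,x_2)(\alpha)$.

Let $\mathcal N_i$ be the image of $df_i:\nu_i^*T_{\mathbb P^2}\to\nu_i^*\mathcal O(b_i)$. The kernel of this map is $\mathcal M_i^{-1}$, so $\mathcal N_i\cong\mathcal M_i(3)$. Since $\mathcal M_i\subset\Omega_{\tilde B_i}$, Clifford's theorem gives $h^0(\mathcal M_i)\le t_i/2$. Thus
$$h^0(\mathcal N_i)\le t_i/2+3b_i.$$

As $\tilde B_i$ is smooth over $K'$, the derivation $D$ extends locally to a derivation $\tilde D$ of its structure sheaf. Applying $\tilde D$ to the affine equation $f_i(x,y)=0$ gives
$$Df_i=-(\partial_xf_i)\tilde Dx-(\partial_yf_i)\tilde Dy\quad\text{on }\tilde B_i.$$
Hence $D\mapsto(Df_i)_i$ is a linear map to $\bigoplus H^0(\mathcal N_i)$.

Suppose that $D$ lies in its kernel, so that $f_i\mid Df_i$ for all $i$. We claim that $D\alpha$ is integral. It suffices to check this over the strict henselization $O$ at each irreducible $\phi\in K'[x_0,x_1,x_2]$. The normalization of $O$ in $L'$ is a product of rings $O[\phi^{1/e}]$. Inertia groups do not change under a purely inseparable extension of constants, so $e=1$ unless $\phi$ is one of the $f_i$. The claim now follows from
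$$D(f_i^{1/e})=\frac{Df_i}{ef_i}\,f_i^{1/e}.$$

So $D\mapsto D\alpha$ maps the kernel into $L'\cap A_J(Y_V)$, whose dimension over $K'$ is at most $\dim A_J(Y_V)$. If also $D\alpha=0$, then $(DP)(\alpha)=0$, and so $DP=0$. Such a $D$ vanishes on $K$, and these derivations form a space of dimension $O(J^2/p)$. Altogether,
$$\dim V\le t/2+3\sum b_i+\dim A_J(Y_V)+O(J^2/p).$$
Proposition 2.1 completes the proof. ∎

### 3.3 From moduli to point counts

We use three standard consequences of Bézout's inequality [He].

- If a subvariety of $\mathbb A^N$ is defined by equations of degree at most $d$, the degrees of its irreducible components sum to at most $d^N$.
- Taking the closure of a linear projection does not increase the degree.
- An irreducible affine variety $V$ over $\overline{\mathbb F}_q$ has at most $(\deg V)q^{\dim V}$ points with coordinates in $\mathbb F_q$. This follows by slicing with coordinate hyperplanes.

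**Theorem 3.3.** *Let $0<\epsilon<1$, and let $p$ and $b$ be sufficiently large in terms of $n$ and $\epsilon$. To each degree-$n$ cover $Y$ over $\mathbb F_q$ with $b(Y)\le b$, one can attach a family $V$ containing a defining polynomial of $Y$, in such a way that:*

(a) $b(Y_V)\le(1+\epsilon)b$;

(b) $\mu(V)\le4\chi(\mathcal O_{Y_V})+\epsilon b^2$;

(c) *for each $M$, at most $q^{M+\epsilon b^2}$ covers $Y$ have $\mu(V)\le M$.*

*Proof.* Put $J=\lceil4/\epsilon\rceil b$. We first work over $\overline{\mathbb F}_p$.

Let $\mathcal A'(J)$ be the subsheaf of $\mathcal A(J)$ generated by its global sections. On a general line, $\mathcal A'$ is a sum of bundles $\mathcal O(-c_i)$ with $0\le c_i\le J$. If its rank is less than $n$, put $c_i=J$ for the missing indices. By (2) we have $\dim A_J(Y)\le\sum\tau(J-c_i)$. Comparing with (4), we get
$$\sum c_i(2J-c_i)\le Jb+2b+2n.$$
This first gives $\sum c_i\le2b<J$, so $\mathcal A'$ has rank $n$. Substituting back then gives $2\sum c_i\le(1+\epsilon)b$.

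Choose $\beta_1,\dots,\beta_n\in A_J(Y)$ generating $\mathcal A'(J)$ at the generic point of $\mathbb P^2$. Choose $\beta_{n+1},\dots,\beta_{2n}$ generating it there and at the finitely many points of codimension one where the first tuple fails to. The discriminants $d_1,d_2$ of the two tuples are nonzero forms, and
$$\deg\gcd(d_1,d_2)=2\sum c_i\le(1+\epsilon)b.\tag{5}$$

Let $W$ be the variety of tuples $(P,P_1,\dots,P_{2n},Q_1,\dots,Q_{2n})$ such that:

- $P$ and the $P_i$ lie in $\mathbb A_J$;
- each $Q_i$ has degree less than $n$ in $z$, and is homogeneous of degree $nJ$ when $z$ has weight $J$;
- $P$ divides each $(P')^nP_i(Q_i/P')$, where $P'=\partial P/\partial z$.

It is defined by equations of degree $O(1)$ in $O(J^2)$ variables. The degrees of its components therefore sum to $e^{O(J^2)}$.

Given $\alpha,\beta_1,\dots,\beta_{2n}\in A_J(Y)$, let $P,P_1,\dots,P_{2n}$ be their characteristic polynomials. Put $Q_i=\mathrm{Tr}\bigl(\beta_iP(z)/(z-\alpha)\bigr)$, so that $Q_i(\alpha)=P'(\alpha)\beta_i$. This defines a morphism $A_J(Y)^{2n+1}\to W$. Choose a component $W'$ containing its image, and let $V$ be the closure of the projection of $W'$ to the coordinate $P$.

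Where $P$ is irreducible, the elements $Q_i(\alpha)/P'(\alpha)$ are integral. The discriminants of the two tuples are $\delta_1^2/\mathrm{disc}\,P$ and $\delta_2^2/\mathrm{disc}\,P$, where $\delta_1,\delta_2$ are the determinants formed from the coefficients of the $Q_i$. So irreducibility of $P$, nonvanishing of $d_1d_2$, and the inequality in (5) define an open subset of $W$. This subset meets $W'$, and so contains its generic point. The discriminant of $Y_V$ divides both $d_1$ and $d_2$ at that point, which proves (a).

Part (b) follows from Theorem 3.2.

For (c), note that the discriminant of $\alpha$ is a nonzero polynomial map of degree $n(n-1)$ on $A_J(Y)$. If $q\ge2n^2$, at least half of the $\mathbb F_q$-rational $\alpha$ therefore generate the field. By Lemma 3.1(a), $Y$ gives at least $q^{\dim A_J(Y_V)}/(2n)$ rational points of $V$, and each of them determines $Y$. So at most $2n(\deg V)q^{\mu(V)}$ covers are attached to $V$. Summing over $V$ gives $e^{O(J^2)}q^M$, which is at most $q^{M+\epsilon b^2}$ for large $p$. ∎

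The proof with $\epsilon=1/2$ shows that every cover has a defining polynomial in $\mathbb A_J(\mathbb F_q)$. Hence, for $p$ large in terms of $n$ and for all $b\ge0$,
$$\#\{Y\text{ of degree }n\text{ over }\mathbb F_q:\ b(Y)\le b\}\le q^{O(b^2+1)}.\tag{6}$$

## 4 Counting extensions of even degree

### 4.1 Fields without a small subfield of index two are negligible

**Proposition 4.1.** *For every $n$ and $\eta>0$ there is $\delta>0$ with the following property. If $p$ and $b$ are sufficiently large in terms of $n$ and $\eta$, then all but at most $q^{(1/n-\delta)b^2}$ of the degree-$n$ covers with $b(Y)\le b$ have, over $\overline{\mathbb F}_q$, an involution $\iota$ over $\mathbb P^2$ with $b(Y/\iota)\le\eta b$.*

*Proof.* Apply Theorem 3.3 with $\epsilon=\delta$. By part (c), we may assume that $\mu(V)>(1/n-2\delta)b^2$. Let $b'=b(Y_V)$, and let $e_i$ be the splitting degrees of $Y_V$. Part (b) and (3) give
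$$\sum e_i^2\ge\Bigl(\frac1{2n}-2\delta\Bigr)b^2.$$
By (1) and part (a), it follows that $b'=(1+O(\delta))b$ and that
$$\sum e_i\Bigl(\frac{b'}n-e_i\Bigr)=\frac{b'^2}{2n}-\sum e_i^2=O(\delta b^2).$$

Every term on the left is nonnegative. So each $e_i$ is within $O(\delta b)$ of either $0$ or $b'/n$. Since $\sum e_i=b'/2$, exactly $n/2$ of them are near $0$ when $\delta$ is small.

The corresponding summands of $\mathcal A|_\ell$ form a subalgebra, because there is no nonzero map $\mathcal O(-e_i-e_j)\to\mathcal O(-e_l)$ when $e_l>e_i+e_j$. Being a subbundle, this subalgebra is normal. It defines a cover of $\ell$ of degree $n/2$ with discriminant of degree $O(\delta b)$.

Since $C$ and $Y_V$ have the same monodromy group, this cover is the line section of a quotient $Y_V/\iota$. Thus $b(Y_V/\iota)=O(\delta b)$. For small $\delta$, Lemma 3.1(b) finishes the proof. ∎

### 4.2 The number of divisor classes

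In the rest of this section, $Z$ is a cover of degree $r$ over $\mathbb F_q$, and $p$ is large in terms of $r$. We put $a=b(Z)$ and $w=a+2$. We need estimates that are uniform in $Z$.

**Lemma 4.2.** *For $u\ge0$, at most $q^{O(w^2+wu)}$ classes in $\mathrm{Cl}(Z)$ contain an effective divisor of degree at most $u$. Moreover, $\#\mathrm{Cl}(Z)[2]\le q^{O(w^2)}$.*

*Proof.* Let $S$ be the minimal resolution of $Z$, with its map $\sigma:S\to\mathbb P^2$. We have $h^2(\mathcal O_S)\le h^2(\mathcal O_Z)$. So (3) and Proposition 2.1 give $h^i(\mathcal O_S)=O(w^2)$ for all $i$, as well as $K_S^2\ge-6a$. Noether's formula and the inequality $b_1(S)\le2h^1(\mathcal O_S)$ now bound $b_2(S)$. Hence the geometric Picard number $\rho$ of $S$ is $O(w^2)$.

By the Hodge index theorem,
$$\|D\|^2=2(HD)^2-rD^2$$
is a positive definite integral form on numerical classes.

Let $\Gamma$ be an irreducible curve on $S$ over $\overline{\mathbb F}_q$ that is not contracted by $\sigma$. The divisor $\sigma^*\sigma(\Gamma)-\Gamma$ is effective and $R$ is nef, so $K_S\Gamma\le R\Gamma\le aH\Gamma$. Adjunction gives $\Gamma^2\ge-wH\Gamma$. Therefore the strict transform $D$ of a reduced divisor of degree at most an integer $v$ satisfies
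$$\|D\|^2\le X:=2v^2+rwv.$$

We count such classes by the polynomial method for sets with few distances (cf. [LRS]). The polynomial
$$\prod_{i=1}^{4X}\bigl(\|\xi-D\|^2-i\bigr)$$
in $\xi\in\mathbb R^\rho$ is nonzero at $D$ and vanishes at all the other classes. These polynomials are therefore linearly independent, and the number of classes is at most
$$\binom{\rho+8X}{\rho}=\sum_j\binom\rho j\binom{8X}j\le e^{2\sqrt{8\rho X}}=e^{O(wv+w^{3/2}v^{1/2})}.$$

An effective divisor of degree at most $u$ can be written as $\sum_j2^jD_j$, with $D_j$ reduced of degree at most $u/2^j$. Multiplying the bounds, we find that its strict transform lies in one of $e^{O(w^2+wu)}$ numerical classes.

It remains to bound the image in $\mathrm{Cl}(Z)$ of the numerically trivial classes $T\in\mathrm{Pic}(S)$. Riemann–Roch and the inequality $\chi(\mathcal O_S)\ge-3a/4$ show that each $T+wH$ is effective. Now $Z$ has at most $2^{rv}q^{\tau(v)}$ effective divisors $D$ of degree $v$, because $D\le\pi^*\pi_*D$. Taking $v=rw$ gives $q^{O(w^2)}$ classes, and the first assertion follows.

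Distinct classes of order two give distinct geometric quadratic extensions of $\mathbb F_q(Z)$ that are unramified in codimension one. These are covers of degree $2r$ with discriminant of degree $2a$. Each has at most $r$ maps to $Z$ over $\mathbb P^2$, so (6) gives the second assertion. ∎

### 4.3 The main term

For even $d>0$, let $Q(Z,d)$ be half the number of quadratic extensions of $\mathbb F_q(Z)$ whose branch divisor on $Z$ has degree $d$. Such an extension corresponds to a class $M$ of degree $d/2$ and a section of $2M$ with reduced divisor, taken up to squares of constants. Hence
$$Q(Z,d)=\frac1{q-1}\sum_{\deg M=d/2}\#\{0\ne s\in H^0(Z,2M):\ \mathrm{div}\,s\text{ is reduced}\}.\tag{7}$$
Put $\varphi(d)=d(d+3r-a)/(2r)$.

**Proposition 4.3.** *We have $Q(Z,d)\le q^{\varphi(d)+O(w^2)}$. Suppose that $Z$ is fixed and that $d\to\infty$ in a fixed class modulo $2r$. If $Z$ has a divisor of degree $d/2$, then $Q(Z,d)q^{-\varphi(d)}$ tends to a positive limit $c(Z,d)$. Otherwise $Q(Z,d)=0$.*

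*Proof.* For a class $D$, let $u(D)$ be the least degree of an effective divisor whose class lies in $D+\mathbb ZH$. Suppose that $D$ is effective of degree $d$, where for now $d\ge0$ is arbitrary, and put $u=u(D)$.

Apply (2) to $\pi_*\mathcal O_Z(D)$. The terms come from line bundles of degrees $x=u,u+r,\dots,d$ on a curve of genus $g=a/2-r+1$. Each has Euler characteristic $x+1-g=\varphi(x)-\varphi(x-r)$, and their values of $h^1$ sum to at most $2g^2$. Therefore
$$h^0(D)\le\varphi(d)-\varphi(u-r)+2g^2\le\varphi(d)-\frac{u^2}{4r}+O(w^2).\tag{8}$$

By Lemma 4.2, at most $q^{O(w^2+wu)}$ classes of degree $d$ have $u(D)=u$. Summing over $u$ shows that $Z$ has at most $q^{\varphi(d)+O(w^2)}$ effective divisors of degree $d$. With the bound for $\mathrm{Cl}(Z)[2]$, this proves the first assertion.

Now fix $Z$. The number of nonreduced effective divisors of degree $d$ is at most a constant times
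$$\sum_{1\le x\le d/2}q^{\varphi(x)+\varphi(d-2x)}.$$
The exponent is convex in $x$, and its values at the endpoints show that this sum is $o(q^{\varphi(d)})$. We may therefore drop the condition of reducedness in (7).

Index the terms of (7) by $M\bmod\mathbb ZH$, so that the index set is independent of $d$. For a fixed index and large $d$, the number $h^0(2M)$ is given by a Hilbert polynomial with the same first differences as $\varphi$. So $h^0(2M)-\varphi(d)$ is eventually a constant $\lambda(M)$. By (8) and Lemma 4.2, dominated convergence applies, and
$$c(Z,d)=\frac1{q-1}\sum_Mq^{\lambda(M)}.$$
This is positive whenever the sum is nonempty. ∎

## 5 Counting cubic extensions

Cubic algebras $\mathcal O\oplus E$ on $\mathbb P^2$, with trace-zero part $E$, are equivalent to pairs $(E,\psi)$, where $E$ is a bundle of rank two and $\psi$ is a section of
$$\mathcal V=\mathcal Hom(\mathrm{Sym}^3E,\det E).$$
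Here $\psi(\alpha)=\alpha\wedge\alpha^2$ is the index form. The equivalence preserves discriminants and automorphism groups [Mi; Wo, Theorem 2.1].

For a cubic cover $Y$, let $\kappa(Y)$ be the least $j$ with $H^0(E(j))\ne0$. Then
$$b/6\le\kappa(Y)\le b/2.\tag{9}$$
Indeed, if $0\ne\alpha\in H^0(E(\kappa))$, then $\psi(\alpha)$ is a nonzero form of degree $3\kappa-b/2$. The upper bound follows from (4), which gives $\dim A_{b/2}(Y)>\tau(b/2)$.

### 5.1 Fields without a small generator are negligible

Let $Y$ be a cubic cover over an algebraically closed field, and write $\kappa=b/4+s$. By minimality, a nonzero section of $E(\kappa)$ vanishes on a finite scheme. Let $l$ be its length and $\mathcal I$ its ideal sheaf. There is an exact sequence
$$0\to\mathcal O\to E(\kappa)\to\mathcal I(2s)\to0,\tag{10}$$
from which
$$\chi(\mathcal O_Y)=b^2/16+s^2-l+O(b).\tag{11}$$
Thus Theorem 3.2 is strong when $l$ is large. The next lemma is strong when $l$ is small.

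**Lemma 5.1.** *The cover $Y$ is defined over a field of transcendence degree at most*
$$\begin{cases}b^2/8+3l+10s^2+O(b)&\text{if }s<0,\\ b^2/8+3l-4s^2+O(b)&\text{if }s\ge0.\end{cases}$$

*Proof.* The Hilbert scheme of $l$ points in the plane has dimension $2l$ [F]. The class of the extension (10) lies in the dual of $H^1(\mathcal I(2s-3))$. Minimality of $\kappa$ gives $H^0(\mathcal I(2s-3))=0$, so this space has dimension $l-\tau(2s-3)$. Counting also the coordinates of $\psi$, we obtain a field of definition of transcendence degree at most
$$3l-\tau(2s-3)+h^0(\mathcal V).$$

If $s<0$, then (10) splits on a general line. The summands of $\mathcal V|_\ell$ then have degrees $b/4\pm s$ and $b/4\pm3s$. By (2), $h^0(\mathcal V)\le b^2/8+10s^2+O(b)$, as required.

Now let $s\ge0$. Suppose that $j\ge0$ and that $\mathcal V(-j)$ has a nonzero section $\xi$. We prove two claims.

*First, $j\le b/2-\kappa=b/4-s$.* Suppose that the cubic form $\xi$ is irreducible over the function field of $\mathbb P^2$. It then makes $\mathcal O\oplus E(j)$ into a domain with discriminant of degree $b-4j$. Let $Y'$ be the normalization, and let $h$ be the degree of the index, so that $b(Y')+2h=b-4j$. By (9), $Y'$ has a nonzero trace-zero element of degree $b(Y')/2$. Multiplying it by the index shows that
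$$\kappa\le j+h+b(Y')/2=b/2-j.$$

Suppose instead that $\xi$ is reducible. Identify $\mathcal V$ with $(\mathrm{Sym}^3E)(b)$. By Gauss's lemma, $\xi$ is the product of a section of $E(j_1)$ and a section of $(\mathrm{Sym}^2E)(j_2)$, where $j_1+j_2=b-j$. We have $j_1\ge\kappa$. If the quadratic factor has nonzero discriminant, then $2j_2-b\ge0$. Otherwise it splits, and $j_2\ge2\kappa\ge b/2$. In either case $j\le b/2-\kappa$.

*Second, $\mathcal V(-j)|_\ell$ has no summand of negative degree.* The least degree of a summand is $3e_1-b/2-j$. If this is negative, then $e_1<b/4$ by the first claim, and $\xi$ vanishes on $\mathcal O(-e_1)\subset E|_\ell$. This subbundle gives a section over $\ell$ of the bundle of lines in $E$. The section lies in a component of $\{\xi=0\}$ dominating $\mathbb P^2$. That component is separable over $\mathbb P^2$, so by Bertini's theorem it has degree one. It therefore comes from a saturated subsheaf $\mathcal O(-e_1)\subset E$. This contradicts $\kappa\ge b/4$.

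The two claims and (2) give
$$h^0(\mathcal V)\le\sum_{0\le j\le b/4-s}(b-4j+4)=b^2/8-2s^2+O(b).$$
Since $\tau(2s-3)=2s^2+O(b)$, the lemma follows. ∎

**Proposition 5.2.** *If $p$ and $b$ are sufficiently large, at most $q^{0.18b^2}$ cubic covers over $\mathbb F_q$ have $b(Y)=b$ and $\kappa(Y)>0.241b$.*

*Proof.* Apply Theorem 3.3 with $\epsilon=10^{-4}$. Let $b',s,l$ be the invariants of $Y_V$. By Lemma 3.1(a), $\kappa(Y_V)\ge\kappa(Y)>0.24b'$, so $s>-0.01b'$. Theorem 3.3(b) and (11) give
$$\mu(V)\le b'^2/4+4s^2-4l+\epsilon b^2+O(b).$$
Lemma 5.1 also bounds $\mu(V)$. Adding three times the first bound to four times the second eliminates $l$, and gives
$$7\mu(V)\le\tfrac54b'^2+52\min(s,0)^2+3\epsilon b^2+O(b)\le1.2552\,b'^2+3\epsilon b^2+O(b).$$
Thus $\mu(V)\le0.1795b^2$ for large $b$. Now apply Theorem 3.3(c). ∎

### 5.2 Generators of large index are negligible

For a cubic cover over $\mathbb F_q$, put $i(Y)=3\kappa(Y)-b/2$. This is the degree of the index of a generator of least degree. If $b=6k-2\gamma$ as in Theorem 1, then $i(Y)\ge0$ and $i(Y)\equiv\gamma\pmod3$. Put
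$$\Theta=\tfrac{13}{72}b^2+\tfrac54b.$$

**Lemma 5.3.** *For $0\le i\le b/2$, the number of cubic covers with $b(Y)=b$ and $i(Y)=i$ is at most*
$$q^{\Theta-\frac5{18}bi+\frac{11}9i^2+2i+3}.$$

*Proof.* Choose $0\ne\alpha\in H^0(E(\kappa))$, with minimal polynomial $z^3+uz+v$. The forms $u$ and $v$ have degrees $2\kappa$ and $3\kappa$. The index $g=\psi(\alpha)$ has degree $i$, and $(4u^3+27v^2)/g^2$ defines the discriminant of $Y$.

We claim that $g$ and $u$ determine $v\bmod g^2$ up to at most $2^i$ possibilities. Let $\phi$ be irreducible, and let $\phi^e$ exactly divide $g$, where $e\ge1$. If $\phi\nmid u$, the congruence $27v^2\equiv-4u^3\pmod{\phi^{2e}}$ has at most two solutions.

If $\phi\mid u$, then $\phi\mid v$. The polynomial is not Eisenstein at $\phi$, since $\phi\mid g$, so in fact $\phi^2\mid v$. By minimality $\alpha/\phi$ is not integral, which leaves two cases.

- If $\mathrm{ord}_\phi u=1$, then $4u^3+27v^2$ has order $3$.
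- If $\mathrm{ord}_\phi u\ge2$ and $\mathrm{ord}_\phi v=2$, then it has order $4$, and $Y$ is totally ramified at $\phi$.

In both cases $e=1$, so $v\equiv0\pmod{\phi^{2e}}$. This proves the claim.

The number of covers is therefore at most $2^iq^{\tau(i)+\tau(2\kappa)+\tau(3\kappa-2i)}$. Substituting $\kappa=b/6+i/3$ gives the lemma. ∎

### 5.3 A squarefree sieve

**Lemma 5.4.** *Fix $\gamma\in\{0,1,2\}$. Consider binary cubic forms whose coefficients $a_0\ne0,a_1,a_2,a_3$ are ternary forms over $\mathbb F_q$ of degrees $\gamma$, $k$, $2k-\gamma$ and $3k-2\gamma$. The proportion of them with squarefree discriminant $\Delta$ tends to $1$ as $k\to\infty$.*

*Proof.* Put $b=6k-2\gamma$ and $d=3k-2\gamma$. We have
$$27a_0^2\Delta=4I^3-G^2,\qquad I=a_1^2-3a_0a_2,\qquad G=2a_1^3-9a_0a_1a_2+27a_0^2a_3.$$
After discarding a proportion $o(1)$ of the forms, we may assume that $I\ne0$ and that $a_0,a_1$ are coprime. Fix $a_0,a_1,a_2$, and choose $a_3$ at random. At most two choices give $\Delta=0$, and we discard them. We bound the probability that $\phi^2\mid\Delta$ for some irreducible form $\phi$.

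There are $O(b)$ forms $\phi$ dividing $a_0I$, up to scalars. Modulo each of them, $\Delta$ is a nonzero polynomial of degree at most two in $a_3$. Their total contribution is $O(bq^{-d})$.

If $\phi\nmid a_0I$, then $a_3$ lies in at most two classes modulo $\phi^2$. The forms $\phi$ of degree at most $b/3$ therefore contribute at most
$$\sum_{1\le j\le b/3}2q^{\tau(j)+\tau(d-2j)-\tau(d)}=o(1).$$

In the remaining case $\Delta=\phi^2\Delta_1$ with $\deg\Delta_1<b/3$, and there are $q^{b^2/18+O(b)}$ choices of $\Delta_1$. Fix one, and consider the normalization of $\mathbb F_q[x_0,x_1,x_2][\sqrt{-27\Delta_1}]$. This graded domain has at most $q^2$ units, and $4I^3$ has $2^{O(b)}$ divisors in it up to units. The element $\xi=G+a_0\phi\sqrt{-27\Delta_1}$ is one of these divisors, and $2G=\xi+4I^3/\xi$. So at most $q^{b^2/18+O(b)}=o(q^{\tau(d)})$ values of $a_3$ arise in this case. ∎

## 6 Proof of the main theorems

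*Proof of Theorem 1.* The exponent of $q$ in the theorem is $\Theta-\frac49b\gamma+O(1)$. Since $0.18<13/72$, Proposition 5.2 allows us to discard the covers with $i(Y)>0.223b$.

Consider next the range $\gamma+3\le i\le0.223b$. The exponent in Lemma 5.3 is convex in $i$. At $i=\gamma+3$, it is smaller than the main exponent by at least $b/2-O(1)$. At $i=0.223b$, it is smaller by a positive multiple of $b^2$, because $\frac{11}9\cdot0.223<\frac5{18}$. So these covers are also negligible.

There remain the covers with $i(Y)=\gamma$, that is, with $\kappa(Y)=k$. Let $0\ne\alpha\in H^0(E(k))$. At a zero of $\alpha$, the nonzero form $\psi(\alpha)$ would vanish to order at least three, which is impossible in degree $\gamma\le2$. Hence $l=0$ and (10) splits:
$$E\cong\mathcal O(-k)\oplus\mathcal O(\gamma-2k).$$
Thus $\psi$ is one of the forms in Lemma 5.4.

Conversely, such a form with squarefree discriminant defines a normal algebra. This algebra is geometrically connected because $H^0(E)=0$, so it defines a cover. By Lemma 5.4 and the orbit-stabilizer formula, the weighted number of these covers is asymptotic to
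$$\frac{(q^{\tau(\gamma)}-1)\,q^{\tau(k)+\tau(2k-\gamma)+\tau(3k-2\gamma)}}{\#\mathrm{Aut}(E)}.$$
Finally, $\#\mathrm{Aut}(E)=(q-1)^2q^{\tau(k-\gamma)}$. ∎

*Proof of Corollary 2.* Let $L=F_0(\sqrt f)$ with $b(L)=b>0$. Let $\mathrm{Sel}\subset L^\times/L^{\times3}$ consist of the classes whose divisors are divisible by three. It is an extension of $\mathrm{Cl}(L)[3]$ by $\mathbb F_q^\times/\mathbb F_q^{\times3}$. Conjugation acts by $-1$ on the first of these groups and trivially on the second. So the minus part of $\mathrm{Sel}$ is $\mathrm{Cl}(L)[3]$.

By Kummer theory, the nonzero elements of this minus part, up to sign, correspond to the nowhere totally ramified cubic fields with quadratic resolvent $F_0(\sqrt{-3f})$. As $L$ varies, these are exactly the cubic fields with squarefree discriminant of degree $b$. They have no nontrivial automorphisms, and the proof of Theorem 1 shows that their number is asymptotic to $N_3(F_0,b)$. ∎

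*Proof of Theorem 4.* Let $Z$ range over the covers given by geometric extensions of $F$ of degree $n/2$. They have degree $r=m/2$ over $\mathbb P^2$. Call $Z$ *admissible* if it has a divisor of degree $b/2-b(Z)$. This depends only on $b\bmod m$.

Admissible covers exist. Indeed, choose finitely many prime divisors on the normalization of $\mathbb P^2$ in $F$ whose degrees have greatest common divisor $g_F$. Choose $\xi\in F$ with valuation one at each of them. The cover $Z$ given by $F(\xi^{2/n})$ has divisors of every degree divisible by $g_F$, and $b(Z)\equiv\frac n2b(F)\equiv b/2\pmod{g_F}$.

Let $a$ be the least value of $b(Z)$ over admissible $Z$. Put
$$\Phi(a')=(b-2a')(b-3a'+3m/2)/m,$$
which is the value of $\varphi(b-2a')$ for a cover with $b(Z)=a'$.

Let $\eta<1/(2m)$ be small in terms of $m$, and let $L$ be counted by $N_n(F,b)$. If two subfields generate $L\overline{\mathbb F}_q$ and have discriminants of degrees $b_1$ and $b_2$, then tameness gives $b\le m(b_1+b_2)$. So for large $b$, the field $L\overline{\mathbb F}_q$ has at most one subfield of index two with discriminant of degree at most $\eta b$. Such a subfield contains $F$ by the same inequality, and it descends to $\mathbb F_q$ by uniqueness. Proposition 4.1, applied in degree $m$, now gives
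$$N_n(F,b)=\sum_{b(Z)\le\eta b}\frac{Q(Z,b-2b(Z))}{\#\mathrm{Aut}(\mathbb F_q(Z)/F)}+O\bigl(q^{(1/m-\delta)b^2}\bigr).$$

The covers with $b(Z)<a$ contribute nothing. By (6) and Proposition 4.3, those with $b(Z)=a'>a$ contribute at most $q$ raised to the power
$$\Phi(a')+O(a'^2)=\Phi(a)-\frac{5(a'-a)b}m+O(a'^2).$$
The implied constant depends only on $m$. For $\eta$ small enough and $a'\le\eta b$, this exponent is at most
$$\Phi(a)-\frac{4(a'-a)b}m+O(a^2).$$
The sum over $a'>a$ is therefore $o(q^{\Phi(a)})$.

Applying Proposition 4.3 to the finitely many remaining covers proves the theorem, with
$$c=\sum_{\substack{Z\text{ admissible}\\ b(Z)=a}}\frac{c(Z,b-2a)}{\#\mathrm{Aut}(\mathbb F_q(Z)/F)}.\qquad∎$$

*Proof of Theorem 3.* A line section of a cover $Z$ of degree $n/2$ has nonnegative genus, so $b(Z)\ge n-2$. The field $F_0(x^{2/n})$ attains this bound and has a divisor of degree one. Hence $a=n-2$ in Theorem 4, for every even $b$. ∎

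*Proof of Theorem 5.* The upper bound follows from Theorem 3.3 and (3).

For the lower bound, put $k=\lfloor b/(n(n-1))\rfloor$. The number of polynomials in $\mathbb A_k(\mathbb F_q)$ that are Eisenstein at $x_0$ is $q^{k^2(1^2+\dots+n^2)/2+O(k)}$. Each defines a cover with $b(Y)\le b$. By (2), each cover arises from at most $q^{\dim A_k(Y)}\le q^{n\tau(k)}$ of them. So the number of covers is at least $q$ raised to the power
$$\frac{2n+5}{12n(n-1)}\,b^2+O(b).$$
The leading coefficient exceeds $1/(6n)$, and every weight is at least $1/n$. ∎
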